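\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\he}{h_{\mathrm{ex}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\avg}[1]{\frac{1}{|#1|}\int_{#1}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}{Theorem}

\title{Stable Ginzburg-Landau Solutions with a Prescribed Number of
Vortices up to Fields of Superheating Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Ginzburg-Landau energy with applied field
$\he$ and small coherence length $\ep$. For all $\he\le c/\ep$, which is
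the order of the superheating field, and every integer $N$ with
$0\le 2\pi N\le|\Omega|\he-C\sqrt{\he|\log\ep|}$, we construct a local
minimizer with exactly $N$ vortices, all of degree one. Such solutions
were known only for fields below a small power of $1/\ep$. The proof uses
no expansion of the total energy. It completes the square against an
explicit vortex field to compute the
cost of moving one vortex with an error that does not depend on $N$.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Let $\Omega\subset\R^2$ be smooth, bounded and simply connected. The energy
of a superconductor with cross-section $\Omega$ in an applied field $\he>0$
is
\begin{equation}
\E(u,A)=\frac12\int_\Omega|\nabla_Au|^2+(\curl A-\he)^2
+\frac{(1-|u|^2)^2}{2\ep^2},
\end{equation}
where $u\in H^1(\Omega,\mathbb C)$, $A\in H^1(\Omega,\R^2)$ and
$\nabla_A=\nabla-iA$. Writing $h=\curl A$ for the induced field and
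$\nabla^\perp=(-\p_2,\p_1)$, critical points solve
\begin{equation}\label{GL}
\begin{cases}
-\nabla_A^2u=\ep^{-2}u(1-|u|^2),\quad -\nabla^\perp h=(iu,\nabla_Au)
&\text{in }\Omega,\\
\nu\cdot\nabla_Au=0,\quad h=\he&\text{on }\p\Omega.
\end{cases}
\end{equation}
A \emph{local minimizer} is a pair that minimizes $\E$ in some
$H^1\times H^1$ neighborhood of itself. The zeroes of $u$ are the
\emph{vortices}. We refer to \cite{ss} for background.

For global minimizers the number of vortices is dictated by the applied
field. Real samples show hysteresis, because a vortex has to cross an energy
barrier in order to enter or leave \cite{bl}. The barrier against entry
persists up to the \emph{superheating field}, which is of order $1/\ep$
\cite{bbc,bcm}. This leads to the following question, which Contreras and
Jerrard single out as an open problem in \cite{cj}.
\begin{quote}
\emph{Does \eqref{GL} have stable solutions with any prescribed number of
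vortices below $|\Omega|\he/2\pi$, for fields up to superheating strength?}
\end{quote}

The first branches of stable solutions were found by Serfaty \cite{se}, for
a bounded number $N$ of vortices in a disc. Sandier and Serfaty
\cite[Chapter 11]{ss} treated general domains and slowly growing $N$.
Contreras and Serfaty \cite{cs} reached $N$ of order $|\log\ep|$. The best
result we know of is that of Contreras and Jerrard \cite{cj}: there are
$K_1,\alpha>0$ such that, for small $\ep$, local minimizers with $N$
vortices exist whenever
\begin{equation}\label{cjrange}
K_1\le\he\le\ep^{-\alpha},\qquad
1\le N\le\frac{\he}{2\pi}\big(|\Omega|-\he^{-1/4}\big).
\end{equation}
In all these works the field is at most a small power of $1/\ep$. Our aim is
to reach the order $1/\ep$ itself.

\subsection{Heuristics for point vortices}

The constructions above minimize $\E$ under a constraint. They then use an
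expansion of the total energy to show that the constraint is not active. The
error in the expansion must be smaller than the barrier felt by a single
vortex. This becomes unrealistic for large fields. When $\he\sim1/\ep$ there
may be of order $1/\ep$ vortices, and the depletion of $|u|$ by the boundary
current alone changes the energy by an amount of order $1/\ep^2$.

Consider instead point vortices $a_i$ in the London model
$-\Delta h+h=2\pi\sum_i\delta_{a_i}$. Moving one vortex from $a$ to $b$ adds
a dipole field $G$ to the current. The cross term in the energy is
$2\pi(h(b)-h(a))$, and the term quadratic in $G$ is about
$2\pi\log(|a-b|/\ep)$. Neither involves $N$. So in a minimizing
configuration every vortex lies where $h$ is within about $|\log\ep|$ of its
minimum $m$.

Put $\Lambda=\he-m$. Since $\Delta h\le h$, the field needs a distance of
order $\sqrt{\Lambda/\he}$ to climb from $m$ to its boundary value. The
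vortices therefore avoid the boundary as soon as $\Lambda\gg|\log\ep|$.
Finally, integrating the London equation gives
$|\Omega|\he-2\pi N\le C\sqrt{\Lambda\he}$. Hence $\Lambda$ is large when
$N$ is not too close to $|\Omega|\he/2\pi$.

\subsection{Main results}

\begin{thm}[Stable solutions with $N$ vortices]\label{main}
There are positive constants $\ep_0,c_0,C_0,c$, depending only on $\Omega$,
and a universal constant $R$, with the following property. Let $\ep<\ep_0$,
let $0<\he\le c_0/\ep$, and let $N$ be an integer such that
\begin{equation}\label{range}
0\le2\pi N\le|\Omega|\he-C_0\sqrt{\he|\log\ep|}.
\end{equation}
Then $\E$ has a smooth local minimizer $(u,A)$ for which the following hold.

1. The function $u$ has exactly $N$ zeroes $a_1,\dots,a_N$, each
nondegenerate and of degree $+1$. Outside the discs $B(a_i,R\ep)$ we have
$|u|\ge9/10$.

2. We have $|a_i-a_j|\ge\ep^{0.52}$ for $i\ne j$, and
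$\dist(a_i,\p\Omega)\ge c\,(|\Omega|-2\pi N/\he)$.

3. We have $0\le h\le\he$ in $\Omega$, and $h(a_i)\le\min h+2|\log\ep|$ for
every $i$.
\end{thm}

When $\he\ge C_0^4|\log\ep|^2$, the range \eqref{range} contains the range of
$N$ in \eqref{cjrange}. Smaller fields are covered by \cite{cj}. Together
the two results give the following.

\begin{cor}
For small $\ep$, local minimizers with $N$ vortices exist whenever
$K_1\le\he\le c_0/\ep$ and
$1\le N\le\frac{\he}{2\pi}(|\Omega|-\he^{-1/4})$.
\end{cor}

This answers the question above at the level of the order of the field. We do
not identify the best constant $c_0$. The order cannot be improved, as the
following standard observation on the case $N=0$ shows.

\begin{prop}\label{sharp}
If \eqref{GL} has a solution with $|u|\ge1/2$ in $\Omega$, then
$\he\le C/\ep$, with $C$ depending only on $\Omega$.
\end{prop}

The tool that makes the heuristics rigorous resembles one of Serfaty and Tice
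\cite{st}. They expand the kinetic energy around an explicit field $G$, equal
to a multiple of $\tau/r$ near each vortex. They compute the cross term by
Stokes' theorem and keep the remainder $|\nabla_{A+G}u|^2$. We use similar
expansions to show that the remainder decays towards a vortex
(Lemma \ref{decay}) and to move a vortex (Proposition \ref{move}), and their
device to identify the cores (Proposition \ref{cores}). Their Lorentz space estimate
itself is not needed.

Several other ideas are borrowed. Minimizing under a constraint and then
removing it is the strategy of \cite{se,cs,cj}. Separating points by moving
one of them and using the maximum principle is an argument of Lieb for
Coulomb systems, see \cite{rs}. The differential inequalities on circles
follow Piccinini and Spagnolo \cite{ps}, and the passage from $C^1$ to $H^1$
minimality follows Brezis and Nirenberg \cite{bn}. Standard elliptic
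estimates are used as in \cite{gt}.

\subsection{Plan}

Section 2 sets up a constrained minimization problem. Section 3 contains
estimates on circles. In Section 4 we move vortices and show that the
constraints on their positions are inactive. In Section 5 we remove the
constraints on $|u|$ and prove the main results. One regularity estimate used
there is postponed to Section 6.

\section{The constrained problem}

\subsection{Reminders on the radial vortex}

Let $I(U;B)=\frac12\int_B|\nabla U|^2+\frac12(1-|U|^2)^2$. A map
$U\in H^1_{loc}(\R^2,\mathbb C)$ is \emph{locally minimizing} if no compactly
supported perturbation lowers $I$. Let $V=v_0(r)e^{i\theta}$ be the radial
solution of $-\Delta V=V(1-|V|^2)$ of degree one. Its profile increases from
$0$ to $1$, with $v_0'(0)>0$ and $1-v_0=O(r^{-2})$, and
$I(V;B_S)=\pi\log S+O(1)$. We use the following result of Shafrir, Sandier
and Mironescu \cite{sh,sa,mi}.

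\begin{lem}\label{class}
The map $V$ is locally minimizing. Every nonconstant locally minimizing map
equals $V$ up to a translation, multiplication by a constant of modulus one,
and complex conjugation.
\end{lem}

\subsection{Admissible configurations}

Fix a universal $\delta\in(0,1/100]$ for which Proposition \ref{reg} holds.
Then fix $R\ge10$ such that
\begin{equation}\label{Rchoice}
(1-\delta/4)\min(1,r/R)\le v_0(r)\le Rr/2\qquad\text{for all }r>0.
\end{equation}
Throughout the paper
\[
L=|\log\ep|,\qquad \ell=\ep^{1/2},\qquad s=\ep^{0.52},\qquad
G_p(x)=\frac{(x-p)^\perp}{|x-p|^2}.
\]
We assume the hypotheses of Theorem \ref{main}, with $c_0\le1\le C_0$ and
$\ep$ small. In particular $\he\ge1$. The constants $C,c$ depend only on
$\Omega$, and not on $c_0$ or $C_0$. Terms $o(1)$ tend to zero with $\ep$,
uniformly in $\he$ and $N$.

Given points $a_1,\dots,a_N\in\Omega$, let $d(x)=\min_i|x-a_i|$, with
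$d=\infty$ if $N=0$, and let $f=\min(1,d/(R\ep))$. We call
$(u,A,a_1,\dots,a_N)$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $|a_i-a_j|\ge s$ for $i\ne j$, and $\dist(a_i,\p\Omega)\ge s$;
\item[(A2)] $(1-\delta)f\le|u|\le Rd/\ep$ almost everywhere;
\item[(A3)] $u/|u|$ has degree one on almost every small circle about each
$a_i$.
\end{itemize}

\begin{lem}\label{exist}
If $c_0$ is small, $\E$ has a minimizer among admissible configurations. It
satisfies $|u|\le1$ and $\E(u,A)\le C\ep^{-2}$.
\end{lem}
\begin{proof}
Since $N\le Cc_0/\ep$, we can choose the $a_i$ on the grid $\ell\mathbb Z^2$,
inside a fixed disc compactly contained in $\Omega$. Take $A=0$ and
$u=f\prod_i(x-a_i)/|x-a_i|$. As $|\sum_iG_{a_i}|\le1/d+C/\ep$, the energy of
this configuration is at most $C(\ep^{-2}+NL)\le C\ep^{-2}$.

Conditions (A1)--(A3) are gauge invariant. They are preserved when $u$
converges weakly in $H^1$ and the points converge. So the direct method
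applies in the Coulomb gauge $\dv A=0$, $A\cdot\nu=0$. Truncating $|u|$ at
$1$ preserves admissibility and lowers the energy, whence $|u|\le1$.
\end{proof}

From now on $(u,A,a_1,\dots,a_N)$ is such a minimizer. Write
$u=\rho e^{i\varphi}$ locally and set $Q=\nabla\varphi-A$. Then
$|\nabla_Au|^2=|\nabla\rho|^2+\rho^2|Q|^2$, and $\curl Q=-h$ away from the
$a_i$.

The \emph{cores} are the closed discs of radius $R\ep$ about the $a_i$.
Outside them $1-\delta\le\rho\le1$. A circle is \emph{clean} if it meets no
core. A core at distance $r\ge s/20$ from a point $x$ meets the circles
$\p B(x,t)$ for a set of $t$ of $dt/t$-measure at most $C\ep/r$. Summing and
using (A1), we get for every $x$
\begin{equation}\label{clean}
\int_{\{t\in[s/10,\,2\ep^{1/4}]\,:\ \p B(x,t)\text{ not clean}\}}\frac{dt}t
\le\frac{C\ep^{5/4}}{s^2}=o(1).
\end{equation}

Let $\Pi:\R^2\to\R^2$ be the $2$-Lipschitz map that sends each core to its
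center, is radial on each $B(a_i,2R\ep)$, and is the identity elsewhere. If
$\chi_0$ is Lipschitz, then $\chi=\chi_0\circ\Pi$ is constant on each core
and $\rho^{-1}|\nabla\chi|\le3\operatorname{Lip}\chi_0$. We call $\chi$ the
\emph{flattening} of $\chi_0$.

\subsection{The equation for the induced field}

There is no constraint on $A$, so
\begin{equation}\label{maxwell}
\rho^2Q=-\nabla^\perp h\quad\text{in }\Omega,\qquad h=\he\quad\text{on }\p\Omega.
\end{equation}
Varying the phase gives
\begin{equation}\label{phase}
\int_\Omega\rho^2Q\cdot\nabla\psi=0\qquad\text{whenever }\rho\nabla\psi\in L^2.
\end{equation}
Varying the modulus gives
\begin{equation}\label{VI}
\int_\Omega\nabla\rho\cdot\nabla\psi
+\rho\Big(|Q|^2-\frac{1-\rho^2}{\ep^2}\Big)\psi\ge0
\end{equation}
for every bounded $\psi\in H^1$ such that $\rho+t\psi$ satisfies (A2) for
small $t>0$.

Let $\HH=\{\psi\in H^1(\Omega):\rho^{-1}\nabla\psi\in L^2\}$, and let
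$\HH_0=\HH\cap H^1_0$. By \eqref{maxwell}, $h\in\HH$. Near $a_i$ the weight
$\rho$ is comparable to $|x-a_i|$. Poincar\'e's inequality on dyadic annuli
therefore gives each $\psi\in\HH$ a value $\psi(a_i)$, with
$|x-a_i|^{-2}(\psi-\psi(a_i))\in L^2$. In particular the functions that are
constant near each $a_i$ are dense in $\HH$. Testing $\curl Q$ against them
and using (A3) and \eqref{maxwell}, we obtain
\begin{equation}\label{london}
\int_\Omega\rho^{-2}\nabla h\cdot\nabla\psi+h\psi=2\pi\sum_i\psi(a_i)
\qquad\text{for all }\psi\in\HH_0.
\end{equation}
The De Giorgi estimates, applied on dyadic annuli near the $a_i$, show that
$h$ is continuous on $\overline\Omega$. We set
\[
m=\min_{\overline\Omega}h,\qquad \Lambda=\he-m.
\]
We also set $\hat h=\min(h,\he)$ in $\Omega$, and $\hat h=\he$, $\rho=1$
outside $\Omega$.

\begin{lem}\label{maxp}
The following hold.

1. We have $0\le h\le C\sqrt L/\ep$.

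2. Let $D\subset\Omega$ be open. If $h\le k$ on $\p D$ and at the vortices in
$D$, then $h\le k$ in $D$.

3. We have $-\dv(\rho^{-2}\nabla\hat h)\ge-\he$ in $\R^2$.

4. If $\rho^{-1}\nabla w\in L^2$ and $-\dv(\rho^{-2}\nabla w)\ge-M$ in a disc
$B$ of radius $r$, with $M\ge0$, then $w\ge\min_{\p B}w-CMr^2$ in $B$.
\end{lem}
\begin{proof}
Testing \eqref{london} with $\min(h,0)$ gives $h\ge0$. Testing with
$(h-k)_+\mathbf 1_D$ then gives item 2. By \eqref{maxwell},
\begin{equation}\label{stokes}
\int_\Omega\rho^2Q\cdot G_{a_i}=2\pi\,(h(a_i)-\he).
\end{equation}
The left side is at most $C\sqrt L/\ep$, by Lemma \ref{exist} and
$\|\rho G_{a_i}\|_{L^2}^2\le CL$. With item 2 this proves item 1.

For item 3, test with $\psi\min(1,(\he-h)_+/\eta)$, where $\psi\ge0$, and let
$\eta\to0$. Item 4 is Stampacchia's $L^\infty$ estimate, whose proof uses
only the lower bound $\rho^{-2}\ge1$.
\end{proof}

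\section{Estimates on circles}

We begin with a form of Harnack's inequality that is not affected by the
cores.

\begin{lem}\label{harnack}
Let $r\ge s/10$. Let either $w=\hat h$ and $x\in\R^2$, or $w=h$,
$r\le\ep^{1/4}$ and $B(x,2r)\subset\Omega$. Set
\[
K=\inf_{B(x,r)}w-m+r^2\sup w .
\]
Then for a set of $t\in(r,3r/2)$ of positive measure,
\begin{equation}\label{goodcircle}
\max_{\p B(x,t)}w\le m+CK,\qquad
t\int_{\p B(x,t)}\rho^{-2}|\nabla w|^2\le CK^2 .
\end{equation}
In the case $w=h$, the disc $B(x,r)$ contains at most $CK$ vortices.
\end{lem}
\begin{proof}
Let $M=\sup w$ and $z=w-m+Mr^2$. Then $z\ge Mr^2$ and
$-\dv(\rho^{-2}\nabla z)\ge-M$. Let $\chi$ be a flattened cutoff, equal to
$1$ on $B(x,3r/2)$ and supported in $B(x,2r)$. Testing with $\chi^2/z$ gives
Moser's estimate
\[
\int\rho^{-2}\chi^2|\nabla\log z|^2
\le C\int\rho^{-2}|\nabla\chi|^2+C\le C .
\]
Hence $t\int_{\p B(x,t)}\rho^{-2}|\nabla\log z|^2\le C$ for at least half of
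the $t\in(r,3r/2)$. On such a circle $\max z\le C\min z$. Moreover
$\min z\le CK$ there, by item 4 of Lemma \ref{maxp}. This proves
\eqref{goodcircle}.

When $w=h$, \eqref{clean} lets us take the circle clean. The number $n$ of
vortices inside it then satisfies
$2\pi n=\int_{B(x,t)}h+\int_{\p B(x,t)}Q\cdot\tau\le CK$.
\end{proof}

Call a point $p\in\Omega$ \emph{isolated} if $\dist(p,\p\Omega)\ge s$ and
$B(p,s)\setminus\{p\}$ contains no vortex. Every vortex is isolated, by (A1).
Set
\[
E_p(r)=\int_{B(p,r)\cap\Omega}\rho^2|Q|^2
=\int_{B(p,r)\cap\Omega}\rho^{-2}|\nabla h|^2 .
\]
Near a vortex this quantity does not decay with $r$. The remainder obtained
by subtracting $G_p$ from $Q$ does.

\begin{lem}\label{decay}
If $p$ is isolated and $R\ep\le r\le s/4$, then
\begin{equation}\label{dec}
E_p(r)\le C\Big(\frac rs\Big)^{1.9}
\min\big\{(h(p)-m+L)^2,\ \ep^{-7/4}\big\}+C\log\frac r\ep .
\end{equation}
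\end{lem}
\begin{proof}
All discs in this proof are centered at $p$.

\medskip\noindent Step 1.
Let $A'(x)=(x-p)^\perp\int_0^1h(p+t(x-p))\,t\,dt$. Then $\curl A'=h$, and
$|A'|\le Cs\sup h=o(1/s)$ in $B_{s/2}$. Put $G=G_p-A'$ if $p$ is a vortex,
and $G=-A'$ otherwise. Then $Q=G+\nabla\phi$ in $B_{s/2}$, with $\phi$ single
valued. The field $G$ is tangent to the circles about $p$. For
$R\ep\le r\le s/2$ it satisfies
\begin{equation}\label{Gbound}
\int_{B_r}\rho^2|G|^2\le C\log\frac r\ep,\qquad r\int_{\p B_r}|G|^2\le C .
\end{equation}
Let $Y(r)=\int_{B_r}\rho^2|\nabla\phi|^2$, and let $\bar\phi$ be the mean of
$\phi$ on $\p B_r$. By \eqref{phase}, for almost every such $r$,
\[
Y(r)=\int_{\p B_r}\rho^2(\phi-\bar\phi)\,\p_r\phi
-\int_{B_r}\rho^2G\cdot\nabla\phi .
\]
By Wirtinger's inequality the first term is at most $rY'(r)/(2(1-\delta))$.
The second is at most $\delta Y(r)+C\log(r/\ep)$. Since
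$2(1-\delta)^2\ge1.9$, we get
\begin{equation}\label{ode}
1.9\,Y(r)\le rY'(r)+C\log\frac r\ep .
\end{equation}
Integrating this and using \eqref{Gbound} gives
$E_p(r)\le C(r/s)^{1.9}E_p(s/4)+C\log(r/\ep)$. It remains to bound
$E_p(s/4)$ in two ways.

\medskip\noindent Step 2.
Apply Lemma \ref{harnack} to $h$ with radius $s/4$. Here $K\le h(p)-m+1$, so
we find $t\in(s/4,3s/8)$ with $tY'(t)\le C(h(p)-m+1)^2$. Using \eqref{ode} at
this radius, we obtain $E_p(s/4)\le C(h(p)-m+L)^2$.

\medskip\noindent Step 3.
Let $t\in[s,\ep^{1/4}]$ be such that $\p B_t$ is clean, and extend $h$ by
$\he$ outside $\Omega$. If $\p B_t\subset\Omega$, then $B_t\subset\Omega$,
and we let $\bar h$ be the mean of $h$ on $\p B_t$. Otherwise we let
$\bar h=\he$, and $h-\bar h$ vanishes somewhere on the circle. In both cases
$\int_{\p B_t}(h-\bar h)^2\le4t^2\int_{\p B_t}|\p_\tau h|^2$.

Test \eqref{london} with $h-\bar h$ on $B_t\cap\Omega$. This set contains at
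most $Ct^2/s^2\le C\ep^{-0.54}$ vortices, and $|h-\bar h|\le C\sqrt L/\ep$.
So for almost every such $t$,
\[
E_p(t)\le\int_{\p B_t\cap\Omega}\rho^{-2}(h-\bar h)\,\p_rh+\ep^{-7/4}
\le\frac{t\,E_p'(t)}{1-\delta}+\ep^{-7/4}.
\]
We integrate over the clean radii, using \eqref{clean} and
$E_p\le C\ep^{-2}$. This gives
\[
E_p(s)\le\ep^{-7/4}+C\big(s\,\ep^{-1/4}\big)^{1-\delta}\ep^{-2}
\le C\ep^{-7/4}.\qedhere
\]
\end{proof}

\section{Moving a vortex}

\subsection{Completing the square}

\begin{prop}\label{move}
Let $a$ be a vortex, and let $b$ be an isolated point that is not a vortex.
Then
\begin{equation}\label{moveineq}
h(a)\le h(b)+\log\frac{|a-b|}\ep+C\big(1+E_a(2R\ep)+E_b(2R\ep)\big).
\end{equation}
\end{prop}
\begin{proof}
Write $Z=1+E_a(2R\ep)+E_b(2R\ep)$ and $D_p=B(p,2R\ep)$, and let
$\Omega'=\Omega\setminus(D_a\cup D_b)$. We keep $A$ and multiply $u$ by
$\frac{x-b}{|x-b|}\big/\frac{x-a}{|x-a|}$. This changes $Q$ into $Q+G$, where
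$G=G_b-G_a$. We then repair the new map in the two discs.

In $D_b$ we replace $\rho$ by $\min(\rho,|x-b|/(R\ep))$. In $D_a$ we replace
$\rho$ by $\max(\rho,\zeta)$, where $\zeta$ is a cutoff supported in $D_a$
and equal to $1$ on the core. On the annulus $D_a\setminus B(a,R\ep)$ we have
$Q+G=\nabla\phi-A'$, with $A'$ as in the previous proof. Here $\phi$ is
single valued and its Dirichlet energy is at most $CZ$. We redefine $\phi$ in
the core by an extension with comparable energy.

The new configuration is admissible, with $a$ replaced by $b$. The repairs
raise the energy in $D_a\cup D_b$ by at most $CZ$. By minimality,
\begin{equation}\label{square}
0\le\int_{\Omega'}\rho^2Q\cdot G+\frac12\int_{\Omega'}\rho^2|G|^2+CZ .
\end{equation}
Since $\rho\le1$, the second integral contributes at most
$2\pi\log(|a-b|/\ep)+C$.

For the cross term, let
$\tilde G=(x-b)^\perp/\max(|x-b|,R\ep)^2-G_a$, which equals $G$ on $\Omega'$.
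As in \eqref{stokes},
\[
\int_\Omega\rho^2Q\cdot\tilde G=2\pi\Big(\avg{B(b,R\ep)}h-h(a)\Big).
\]
On $D_a\cup D_b$ we have $\rho|\tilde G|\le C/\ep$, so these discs contribute
at most $CZ$ in absolute value. Finally, \eqref{london} is uniformly elliptic
in $D_b$ and $\ep^2\sup h\le1$. The local boundedness estimate and
Poincar\'e's inequality show that the mean of $h$ on $B(b,R\ep)$ differs from
$h(b)$ by at most $CZ$. Inserting these bounds in \eqref{square} gives
\eqref{moveineq}.
\end{proof}

\subsection{The position of the vortices}

Let $\Phi=|\Omega|\he-2\pi N$. By \eqref{range}, $\Phi^2\ge C_0^2\he L$.

\begin{lem}\label{flux}
If $C_0$ is large enough, then $\Lambda\ge2L$. Moreover every
$x\in\overline\Omega$ with $h(x)\le m+2L$ satisfies
\begin{equation}\label{confine}
\dist(x,\p\Omega)\ge c\,\Phi/\he\ge c\sqrt L\,\ell .
\end{equation}
\end{lem}
\begin{proof}
Let $\Lambda'=\max(\Lambda,1)\le\he$ and $D=\sqrt{\Lambda'/\he}\in[\ell,1]$.
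Let $\zeta$ be the flattening of $\min(1,\dist(\cdot,\p\Omega)/D)$, so that
$\int_\Omega\rho^{-2}|\nabla\zeta|^2\le C/D$. We test \eqref{london} with
\[
\psi=\min\Big\{1,\ \zeta^2e^{(\hat h-m)/\Lambda'}
+\frac{(h-\he)_+}{\Lambda'}\Big\}.
\]
Completing the square separately on $\{h<\he\}$ and on $\{h>\he\}$ shows that
$\nabla h\cdot\nabla\psi\ge-e^2\Lambda'|\nabla\zeta|^2$. Also $0\le\psi\le1$,
and $\psi=1$ at distance more than $2D$ from $\p\Omega$. Hence
\[
2\pi N\ge m(|\Omega|-CD)-C\Lambda'/D\ge|\Omega|\he-C\sqrt{\Lambda'\he}.
\]
Therefore $\Lambda=\Lambda'\ge c\,\Phi^2/\he\ge cC_0^2L$.

Now apply Lemma \ref{harnack} to $\hat h$ at $x$, with
$r=\max(s,2\dist(x,\p\Omega))$. The circle that it provides is not contained
in $\Omega$, because $\Omega$ is simply connected. So $\hat h=\he$ at some
point of this circle, and
\[
\Lambda\le C\big(L+\he\dist(x,\p\Omega)^2\big).
\]
For large $C_0$ the term $CL$ is at most $\Lambda/2$, and \eqref{confine}
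follows.
\end{proof}

We fix such a $C_0$ from now on.

\begin{prop}\label{position}
Every vortex satisfies $h(a_i)\le m+2L$, and hence \eqref{confine}. Moreover
$h\le\he$ in $\Omega$, and $|a_i-a_j|>2s$ for $i\ne j$.
\end{prop}
\begin{proof}
Step 1.
Let $b$ be a minimum point of $h$. By \eqref{confine},
$B(b,2s)\subset\Omega$. Apply Lemma \ref{harnack} to $h$ at $b$ with $r=s$.
Since $K=s^2\sup h=o(1)$, there is no vortex in $B(b,s)$. So $b$ is isolated,
and $E_b(2R\ep)\le C$ by \eqref{dec}.

Let $a$ be a vortex and put $X=h(a)-m$. We bound the minimum in \eqref{dec}
by the geometric mean of its two entries. As $(\ep/s)^{1.9}=\ep^{0.912}$,
\[
E_a(2R\ep)\le C+C\ep^{0.912}\ep^{-7/8}(X+L)=C+o(1)(X+L).
\]
Proposition \ref{move} now gives $X\le L+C+o(1)(X+L)$. Therefore $X\le2L$ and
$E_a(2R\ep)\le C$. Since $\Lambda\ge2L$, item 2 of Lemma \ref{maxp} yields
$h\le\he$.

\medskip\noindent Step 2.
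Suppose that $|a_i-a_j|\le2s$ for some $i\ne j$. By \eqref{confine} we may
apply Lemma \ref{harnack} to $h$ at $a_i$ with $r=\ell$, and then
$K\le2L+1$. Thus $B(a_i,\ell)$ contains at most $CL$ vortices. By item 2 of
Lemma \ref{maxp}, $h\le m+CL$ in this disc.

Since $Ls\ll\ell$, there is a disc $B=B(a_i,t)$, with $t\in(\ell/4,\ell/2)$,
whose boundary is at distance at least $s$ from all vortices. Let $b$ now be
a minimum point of $h$ on $\p B$. It is isolated, and $E_b(2R\ep)\le C$ by
\eqref{dec}. Applying Proposition \ref{move} to $a_i$ and to $a_j$ gives
\begin{equation}\label{two}
h(a_i)+h(a_j)\le2h(b)+L+C .
\end{equation}

Let $v$ solve $-\dv(\rho^{-2}\nabla v)=2\pi(\delta_{a_i}+\delta_{a_j})$ in
$B$, with $v=0$ on $\p B$, in the same weak sense as \eqref{london}. Item 4
of Lemma \ref{maxp}, applied to $h-v$ with $M=\he$, gives $h\ge h(b)+v-C$ in
$B$. With \eqref{two} this yields
\begin{equation}\label{vup}
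\frac1{2\pi}\int_B\rho^{-2}|\nabla v|^2=v(a_i)+v(a_j)\le L+C .
\end{equation}

On the other hand, consider a clean circle of radius $r$ that encloses $k$ of
the two points. The flux of $\rho^{-2}\nabla v$ through it is $-2\pi k$. So
the integral of $\rho^{-2}|\nabla v|^2$ over it is at least
$2\pi(1-\delta)^2k^2/r$. We use the circles about $a_i$ and about $a_j$ with
radii in $(R\ep,s/2)$, and then the clean circles about $a_i$ with radii in
$(3s,t)$. By \eqref{clean},
\[
\frac1{2\pi}\int_B\rho^{-2}|\nabla v|^2
\ge(1-\delta)^2\Big(2\log\frac s\ep+4\log\frac\ell s\Big)-C
=1.04\,(1-\delta)^2L-C .
\]
Since $1.04\,(1-\delta)^2>1.01$, this contradicts \eqref{vup}.
\end{proof}

In particular (A1) is inactive. Also, \eqref{dec} now gives, for every
vortex $a$,
\begin{equation}\label{dec2}
E_a(r)\le C(r/s)^{1.9}L^2+C\log(r/\ep)\qquad\text{for }R\ep\le r\le s/4 .
\end{equation}

\section{Proof of the main results}

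It remains to show that (A2) is inactive. We treat the neighborhoods of the
vortices first, and then the rest of the domain.

\subsection{The cores}

\begin{prop}\label{cores}
Fix $S_0\ge R$. If $\ep$ is small, then in each disc $B(a_i,2S_0\ep)$ the
function $u$ solves the first equation of \eqref{GL} and satisfies
\begin{equation}\label{strict}
(1-\delta/2)f\le|u|\le\tfrac34Rd/\ep .
\end{equation}
\end{prop}
\begin{proof}
Take any sequence $\ep\to0$, with any allowed $\he$ and $N$ and any vortex
$a$. It is enough to prove the claim along a subsequence. Near $a$ choose a
gauge in which $\dv A=0$ and $|A|\le C\he s$, and put $U_\ep(y)=u(a+\ep y)$.
The rescaled potential tends to $0$ uniformly. So on a fixed disc, and for
maps of bounded energy, it changes the energy by $o(1)$.

\medskip\noindent Step 1.
Use \eqref{VI} with $\psi=\chi^2(f-\rho)$, where $\chi$ is a cutoff equal to
$1$ on $B(a,T\ep)$ and supported in $B(a,2T\ep)$. Since $f\le2\rho$, we get
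\[
\int_{B(a,T\ep)}|\nabla\rho|^2+\frac{(1-\rho^2)^2}{\ep^2}
\le C\big(1+E_a(2T\ep)\big).
\]
By \eqref{dec2}, for each fixed $T\ge R$ and for small $\ep$,
\begin{equation}\label{logT}
I(U_\ep;B_T)\le C\log T .
\end{equation}
After extraction, $U_\ep\rightharpoonup U$ in $H^1_{loc}(\R^2)$.

\medskip\noindent Step 2.
For a map $W=\rho e^{i(\theta+\phi)}$ on $\p B_S$, with $\phi$ single valued
and $1-\delta\le\rho\le1$, set
\[
\omega_W(S)=S\int_{\p B_S}|\p_\tau\phi|^2+|\p_\tau\rho|^2+(1-\rho^2)^2 .
\]
If $S\ge2R$, then $W$ extends to $B_S$ with energy at most
$I(V;B_S)+C(\omega_W(S)+1/S)$. To see this, interpolate linearly between
$\phi$ and its mean on $S/2<r<S$, and between $\rho$ and $v_0$ on $S-1<r<S$.
Where the modulus is radial, the cross term between $\nabla\theta$ and
$\nabla\phi$ integrates to zero on each circle. The remaining layer costs at
most $C(\omega_W(S)+1/S)$.

In the same way $W$ extends to $B_{2S}\setminus B_S$, so as to equal a
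rotation of $V$ on $\p B_{2S}$, with energy at most
$I(V;B_{2S}\setminus B_S)+C(\omega_W(S)+1/S)$.

The inward extension is admissible, by \eqref{Rchoice}. Writing
$\omega_\ep=\omega_{U_\ep}$, minimality gives
\begin{equation}\label{comp}
I(U_\ep;B_S)\le I(V;B_S)+C(\omega_\ep(S)+1/S)+o(1),
\end{equation}
as long as $S$ and $\omega_\ep(S)$ stay bounded.

\medskip\noindent Step 3.
We complete the square on $\p B_t$ for $t\ge R$. As
$\int_{\p B_t}\p_\tau\phi=0$,
\[
\frac12\int_{\p B_t}\rho^2\Big|\frac1t+\p_\tau\phi\Big|^2
=\frac\pi t+\frac12\int_{\p B_t}\rho^2|\p_\tau\phi|^2
-\int_{\p B_t}(1-\rho^2)\Big(\frac1{2t^2}+\frac{\p_\tau\phi}t\Big).
\]
The last term is absorbed by Young's inequality. So the energy of $U_\ep$ on
$\p B_t$ is at least $\pi/t+\omega_\ep(t)/(8t)-C/t^3$.

For large $T$, \eqref{logT} provides $S\in[\sqrt T,T]$ with
$\omega_\ep(S)\le C$. Comparing the bound on circles with \eqref{comp}, we
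get $\int_R^{\sqrt T}\omega_\ep(t)\,dt/t\le C$ for small $\ep$, with $C$
independent of $T$. By Fatou's lemma there are $S_k\to\infty$ such that
$\liminf_\ep\omega_\ep(S_k)\to0$. Lower semicontinuity and \eqref{comp} then
give
\[
\omega_U(S_k)\to0,\qquad
\limsup_k\big(I(U;B_{S_k})-I(V;B_{S_k})\big)\le0 .
\]

Let $W$ be a compactly supported perturbation of $U$. Extend it outward from
$\p B_{S_k}$ as in Step 2, and use the minimality of $V$. This gives
$\liminf_k(I(W;B_{S_k})-I(V;B_{S_k}))\ge0$. Hence $U$ is locally minimizing.
It has degree one and vanishes at $0$, so $U=e^{i\alpha}V$ by Lemma
\ref{class}.

\medskip\noindent Step 4.
Fix $S=S_k>2S_0$, and a subsequence along which the traces of $U_\ep$ are
bounded in $H^1(\p B_S)$. These traces converge in $H^{1/2}\cap C^0$. Let
$W_\ep$ be any minimizer of the rescaled energy in $B_S$, with the same
potential and the same trace as $U_\ep$, but with no constraint.

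Then $|W_\ep|\le1$, and $\Delta W_\ep$ is bounded in $L^2(B_S)$. By elliptic
estimates the $W_\ep$ are precompact in
$H^1(B_S)\cap C^0(\overline{B_S})\cap C^1_{loc}(B_S)$. Any limit minimizes
$I$ with trace $e^{i\alpha}V$. Extended by $e^{i\alpha}V$ it is locally
minimizing, so it equals $e^{i\alpha}V$ by Lemma \ref{class}.

Consequently $W_\ep$ has a single zero, which has degree one and tends to
$0$. By \eqref{Rchoice}, $W_\ep$ satisfies (A2) with respect to this zero.
Since (A1) is inactive, replacing $U_\ep$ by $W_\ep$ gives an admissible
configuration. It follows that $U_\ep$ is itself an unconstrained minimizer
in $B_S$. So it solves the equation and converges to $e^{i\alpha}V$ in
$C^1_{loc}(B_S)$. As $U_\ep(0)=0$, \eqref{strict} follows from
\eqref{Rchoice}.
\end{proof}

\subsection{Away from the cores}

\begin{prop}\label{away}
If $S_0$ is large and $c_0$ is small, then for small $\ep$ we have
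$\rho\ge1-\delta/2$ almost everywhere on $\{d\ge S_0\ep\}$.
\end{prop}
\begin{proof}
Let $\eta$ be the constant of Proposition \ref{reg}, and let
$x\in\overline\Omega$ satisfy $d(x)\ge S_0\ep$. We apply that proposition on
a disc about $x$ of some radius $r$, after rescaling by $\ep$. Thus $T=r/\ep$
and $q=\ep Q$. The equations it requires are \eqref{phase} and \eqref{VI}.
Since $|\curl q|=\ep^2h\le c_0\ep$, the condition on $\curl q$ holds for
small $c_0$. We must check that the mean of $|q|^2$ is small.

Suppose first that $d(x)\le s/10$, and take $r=d(x)/2$. By \eqref{dec2}, the
mean of $|q|^2$ is at most $CT^{-2}\log T+C(\ep/s)^{1.9}L^2$. This is less
than $\eta^2$ if $S_0$ is large.

Suppose next that $d(x)\ge s/10$. Let $d'=\min(d(x),r_0)$, where $r_0>0$
depends only on $\Omega$ and is fixed below. We claim that
\begin{equation}\label{growth}
0\le h-m\le C(L+\he d'^2)\qquad\text{in }B(x,d')\cap\Omega .
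\end{equation}
If $d'=r_0$, this follows from $0\le h\le\he$. Otherwise apply Lemma
\ref{harnack} to $\hat h$ at the vortex nearest to $x$, with radius $2d'$.
Here $K\le2L+4\he d'^2$. If the resulting circle lies in $\Omega$, then
\eqref{growth} follows from item 2 of Lemma \ref{maxp} and Proposition
\ref{position}. If it does not, then $\he\le m+CK$, and \eqref{growth} is
again clear.

The disc $B(x,d'/2)$ meets no core. We apply Caccioppoli's inequality there,
to $h-\he$ if the disc meets $\p\Omega$. By \eqref{growth},
\[
\frac{\ep^2}{d'^2}\int_{B(x,d'/4)\cap\Omega}|Q|^2
\le C\Big(\frac{\ep L}s+c_0\Big)^2 .
\]
This is as small as we wish. If $\dist(x,\p\Omega)\ge d'/100$, we conclude by
taking $r=d'/100$.

Otherwise, map a neighborhood of $x$ in $\overline\Omega$ conformally into a
half-plane, with derivative of modulus one at $x$. Transport $\rho$ as a
function and $Q$ as a one-form, and extend both by reflection. The test
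functions in \eqref{phase} and \eqref{VI} need not vanish on $\p\Omega$, so
both relations hold across the boundary. The only change is that the
potential term acquires a conformal factor $\kappa$. This factor equals $1$
at the image of $x$, and its Lipschitz constant is bounded in terms of
$\Omega$. The tangential component of $Q$ is even, so $|\curl Q|\le C\he$
still holds. We choose $r_0$ so that $\kappa$ satisfies the hypothesis of
Proposition \ref{reg}, then we choose $c_0$, and we conclude with $r=d'/100$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Proposition \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{cores} and \ref{away}, \eqref{strict} holds throughout
$\Omega$. The first equation of \eqref{GL} holds near the vortices. Elsewhere
all small bounded variations of $u$ are admissible, so it holds there too,
together with its boundary condition. With \eqref{maxwell}, $(u,A)$ solves
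\eqref{GL}. It is therefore smooth in the Coulomb gauge
\cite[Chapter 3]{ss}, which we now adopt.

By \eqref{strict} and (A3), the zeroes of $u$ are exactly the $a_i$, and they
are nondegenerate and of degree one. The remaining assertions in items 1--3
follow from (A1), (A2) and Proposition \ref{position}.

It remains to prove local minimality, and for this $\ep$ is fixed. Let $v$ be
close enough to $u$ in $C^1(\overline\Omega)$. Then $v$ has exactly one zero
near each $a_i$, and no other. By \eqref{strict} and Proposition
\ref{position}, it satisfies (A1)--(A3) with respect to these zeroes. Hence
\begin{equation}\label{C1}
\E(v,B)\ge\E(u,A)\qquad\text{for all such }v\text{ and all }B .
\end{equation}

For each $n$, let $(v_n,B_n)$ minimize $\E$ among the pairs in the Coulomb
gauge with $\|v-u\|_{L^2}\le1/n$. These pairs are bounded in $H^1$. The
equation for $B_n$ bounds $\curl B_n$ in $H^1$, and hence $B_n$ in
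$L^\infty$. The difference $w_n=v_n-u$ solves
\[
-\Delta w_n+\lambda_nw_n=F_n\quad\text{in }\Omega,\qquad
\p_\nu w_n=0\quad\text{on }\p\Omega,
\]
where $\lambda_n\ge0$ is a Lagrange multiplier and
$|F_n|\le C_\ep(1+|v_n|^3+|\nabla v_n|)$.

Testing with $|w_n|^{p-2}w_n$ gives
$\lambda_n\|w_n\|_{L^p}\le\|F_n\|_{L^p}$. So the $W^{2,p}$ estimates hold
uniformly in $\lambda_n$. Using them with $p=2$ and then with $p=4$, we find
that $w_n\to0$ in $C^1(\overline\Omega)$. By \eqref{C1},
$\E(v_n,B_n)\ge\E(u,A)$ for large $n$.

Finally, every pair close enough to $(u,A)$ in $H^1\times H^1$ is gauge
equivalent to a pair in the Coulomb gauge with $\|v-u\|_{L^2}\le1/n$. Hence
$(u,A)$ is a local minimizer.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Solutions satisfy $|u|\le1$. Multiplying the first equation by $u$ gives
$\int_\Omega|\nabla_Au|^2\le|\Omega|/(4\ep^2)$. Since $|u|\ge1/2$, we obtain
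$\|Q\|_{L^2}+\|\nabla h\|_{L^2}\le C/\ep$. Fix $\zeta\in C_c^\infty(\Omega)$
with $\int\zeta=1$. From $\curl Q=-h$ we get $|\int h\zeta|\le C/\ep$. By
Poincar\'e's inequality, $|\int(h-\he)\zeta|\le C/\ep$. Thus $\he\le C/\ep$.
\end{proof}

\section{The regularity estimate}

When $\he\sim1/\ep$ the current is a fixed fraction of $1/\ep$. Linear
estimates for \eqref{london} with a merely bounded coefficient then lose a
small power of $\ep$, which we cannot afford. The next result avoids this
loss by a Campanato iteration. It uses the fact that $\rho^2$ stays close to
$1-\ep^2|Q|^2$. Constants in this section are universal and independent of
$\delta$.

\begin{prop}\label{reg}
For every sufficiently small $\delta>0$ there is $\eta>0$ with the following
property. Let $T\ge1/\eta$. Let $\rho\in H^1(B_T)$ satisfy
$1-\delta\le\rho\le1$, and let $q\in L^2(B_T,\R^2)$ and
$\kappa\in L^\infty(B_T)$ satisfy
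\[
\dv(\rho^2q)=0,\qquad|\curl q|\le\frac\eta T,\qquad
|\kappa(y)-1|\le\frac{\eta|y|}T,\qquad\avg{B_T}|q|^2\le\eta^2 .
\]
Assume that for every bounded $\psi\in H^1_0(B_T)$ with
$\rho+\psi\ge1-\delta$,
\begin{equation}\label{VI2}
\int\nabla\rho\cdot\nabla\psi+\rho\big(|q|^2-\kappa(1-\rho^2)\big)\psi\ge0 .
\end{equation}
Then $\rho\ge1-\delta/2$ almost everywhere in $B_{1/2}$.
\end{prop}
\begin{proof}
For $\xi\in\R^2$ with $|\xi|\le\delta$, let $\rho_\xi=\sqrt{1-|\xi|^2}$ and
$\sigma=\rho-\rho_\xi$. Then $|\sigma|\le\delta$. Define
\[
e(t,\xi)=\avg{B_t}\big(|q-\xi|^2+\sigma^2\big).
\]

\medskip\noindent Step 1.
Take $\psi=-\chi^2\sigma$ in \eqref{VI2}, where $\chi$ is a cutoff equal to
$1$ on $B_{t/2}$ and supported in $B_t$. We have
\[
|q|^2-\kappa(1-\rho^2)
=(\rho+\rho_\xi)\sigma+(|q|^2-|\xi|^2)+(1-\kappa)(1-\rho^2),
\]
and
$|\sigma|\,\big||q|^2-|\xi|^2\big|\le\frac14\sigma^2+C\delta|q-\xi|^2$. It
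follows that
\begin{equation}\label{cacc}
\avg{B_{t/2}}\sigma^2\le C\delta\,\avg{B_t}|q-\xi|^2
+\frac C{t^2}\,\avg{B_t}\sigma^2+C\Big(\frac{\eta t}T\Big)^2 .
\end{equation}
With $\xi=0$ and $t=T$ this gives $e(T/2,0)\le C\eta^2$.

\medskip\noindent Step 2.
We have $\dv q=\dv F$, where
$F=(1-\rho^2)(q-\xi)+(\rho_\xi^2-\rho^2)\xi$ satisfies
$|F|\le2\delta(|q-\xi|+|\sigma|)$. Solve $\Delta p_1=\dv F$ and
$\Delta p_2=\curl q$ in $B_t$, with zero boundary values. Put
$q_2=\nabla p_1+\nabla^\perp p_2$. Then
\[
\avg{B_t}|q_2|^2\le C\delta^2e(t,\xi)+C(\eta t/T)^2,
\]
and $q_1=q-\xi-q_2$ is harmonic. Set $\xi'=\xi+q_1(0)$, so that
\begin{equation}\label{xi}
|\xi'-\xi|^2\le Ce(t,\xi)+C(\eta t/T)^2 .
\end{equation}
Suppose that $|\xi'|\le\delta$. Then
$|\rho_{\xi'}-\rho_\xi|\le2\delta|\xi'-\xi|$. The interior estimate for $q_1$
and \eqref{cacc} give, for $\lambda\le1/4$,
\[
e(\lambda t,\xi')
\le C\big(\lambda^2+\lambda^{-2}(\delta+t^{-2})\big)e(t,\xi)
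+C\lambda^{-2}(\eta t/T)^2 .
\]
Choose first $\lambda$, and then $\delta$ small and $t_*\ge2/\lambda$ large,
so that the coefficient of $e(t,\xi)$ is at most $1/8$ for $t\ge t_*$.

\medskip\noindent Step 3.
We iterate from $t_0=T/2$ and $\xi_0=0$, with $t_k=\lambda^kt_0$, until $t_k$
first falls below $t_*$. By induction $e(t_k,\xi_k)\le C\eta^28^{-k}$. By
\eqref{xi} we then have $|\xi_k|\le C\eta$. This is less than $\delta$ for
small $\eta$, which justifies each step. At the last step $2\le t_k<t_*$, so
\[
\int_{B_2}|q|^2+(1-\rho)^2\le C\eta^2 .
\]
Meyers' estimate \cite{me} now gives $\|q\|_{L^p(B_1)}\le C\eta$ for some
$p>2$. Taking $\psi\ge0$ in \eqref{VI2} shows that
$-\Delta(1-\rho)\le|q|^2$. The local maximum principle yields
$1-\rho\le C\eta$ in $B_{1/2}$, and this is at most $\delta/2$ for small
$\eta$.
\end{proof}

\end{document}
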